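\documentclass[11pt]{article}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Aw}{\mathcal{A}_{\mathrm{w}}}
\newcommand{\kd}{\kappa_{\mathrm{d}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\dv}{\operatorname{div}}
\title{Dimension of global attractors of the periodically forced\\
3D Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
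According to Landau and Lifshitz, a three-dimensional flow in a unit box has
at most about $\kd^3$ degrees of freedom, where $\kd$ is Kolmogorov's
dissipation wavenumber. The known estimates for the dimension of regular
invariant sets of the 3D Navier-Stokes equations give only $\kd^{24/5}$, with
$\kd$ computed from the maximal dissipation rate. We show that for smooth
time-periodic forces the Landau-Lifshitz bound is false and the exponent $24/5$
is optimal. The weak global attractor can contain a smooth periodic solution
whose unstable manifold has dimension at least $\kd^{24/5-\delta}$, for any
$\delta>0$. In addition, we prove that the dimension admits no bound at all in
terms of the mean dissipation rate. Both results are unconditional.
\end{abstract}

\section{Introduction}

The dimension of a global attractor is the usual mathematical measure of the
number of degrees of freedom of a dissipative partial differential equation
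(see Babin \& Vishik \cite{BV} or Temam \cite{T}). For the 3D Navier-Stokes
equations (NSE) the relevant object is the weak global attractor of Foias \&
Temam \cite{FT}. Its structure was described in the language of evolutionary
systems by Cheskidov \& Foias \cite{CF} and Cheskidov \cite{C}: it consists of
the points on complete bounded Leray-Hopf solutions. Cheskidov \& Lu \cite{CL}
and Cheskidov \& Kavlie \cite{CK} extended this theory to time-dependent forces.
The theory does not say how large the attractor is.

The expected answer goes back to Landau \& Lifshitz \cite{LL}. If $\varepsilon$
is the mean rate of energy dissipation and $\nu$ is the viscosity, then
viscosity should suppress all the wavenumbers above
$\kd=(\varepsilon/\nu^3)^{1/4}$. In a unit box this leaves about $\kd^3$
degrees of freedom. In two dimensions the analogous bound $C\kd^2$ is a theorem,
for steady and time-periodic forces alike (see \cite{T} and Chepyzhov \& Vishik
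\cite{CV}).

In three dimensions upper bounds are available only for sets of regular
solutions, and they involve stronger quantities. The estimates of Ruelle
\cite{R}, Lieb \cite{Li}, and Constantin, Foias \& Temam \cite{CFT} use the mean
of $|\nabla u|^{5/2}$ instead of the mean of $|\nabla u|^2$. Constantin, Foias,
Manley \& Temam \cite{CFMT} recovered the exponent $3$ by defining $\kd$ through
the pointwise maximum of $|\nabla u|$. When $\kd$ is defined through the maximum
in time of the total dissipation rate, Gibbon \& Titi \cite{GT} obtained the
exponent $24/5$. Lower bounds have been derived from unstable steady states, such
as Kolmogorov flows (see \cite{BV} and Liu \cite{Liu}). To our knowledge, none
of them exceeds the Landau-Lifshitz count. This leaves the question of whether
the gap between $3$ and $24/5$ is a defect of the method.

In this paper we prove that, for time-periodic forces, it is not. Let $\nu=1$.
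If the force is bounded by $G$ in $H^{-1}$, then every Leray-Hopf solution has
mean dissipation rate at most $G^2$, so the Landau-Lifshitz count is at most
$G^{3/2}$. For every $\delta>0$ and every large $G$ we construct such a force,
smooth and time-periodic, for which
\[
\dim \Aw \geq G^{12/5-\delta}.
\]
This holds for the topological dimension. It comes from the unstable manifold of
a smooth periodic solution $u$ with $\sup_t\|\nabla u\|_2\leq G$, and no such
solution has more than $CG^{12/5}$ unstable directions. We also show that the
dimension can be arbitrarily large while the mean dissipation rate of every
Leray-Hopf solution is arbitrarily small.

The mechanism is the following. A small unstable vortex amplifies a perturbation
exponentially in time. After the vortex is switched off, the perturbation decays
only algebraically. Thus a vortex that is almost always off can still be
unstable. A single vortex can then serve a whole lattice of sites, visiting them
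one after another. Each site contributes an unstable direction, but the
dissipation at any moment is that of one vortex.

The amplifier is the unstable self-similar vortex of Albritton, Bru\'e \&
Colombo \cite{ABC}, which builds on the work of Vishik \cite{V}. The idea of
adding up the instabilities of many well separated vortices was used for steady
2D flows by Ilyin, Kostianko, Stone \& Zelik \cite{IKSZ}. The way a small vortex
responds to a uniform ambient velocity resembles the anisotropic kinetic alpha
effect of Frisch, She \& Sulem \cite{FSS}. What is new here is that the vortices
are separated in time and that perturbations are stored in the resting fluid.

Our forces depend on time and act at small scales. We do not settle whether the
Landau-Lifshitz bound holds for time-independent forces, which is the setting of
\cite{C}, or for forces confined to large scales.

The paper is organized as follows. In Section 2 we recall the weak global
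attractor and define the dissipation wavenumber. In Section 3 we relate the
attractor to Floquet multipliers and recall the upper bounds. Section 4 is
devoted to a single amplifying pulse in $\R^3$. In Section 5 we arrange the
pulses on a lattice and count the unstable directions. Finally, in Section 6 we
obtain the main results, Theorems~\ref{t:main} and \ref{t:mean}.

\section{Weak global attractor}

Consider the 3D NSE on $\TT^3=(\R/2\pi\Z)^3$,
\begin{equation}\label{NSE}
\partial_t u-\Delta u+\PP\,\dv(u\otimes u)=g,
\end{equation}
where $\PP$ is the Leray projector. Other viscosities and box sizes are reduced
to this case by scaling. Let $H$ and $V$ be the spaces of divergence-free vector
fields with zero mean in $L^2(\TT^3)^3$ and $H^1(\TT^3)^3$. We write
$\|\cdot\|_p$ for the $L^p$-norm in space and equip $V$ with the norm
$\|\nabla u\|_2$. The force $g$ is always smooth, $H$-valued, and periodic in
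time. Brackets $\langle\cdot\rangle$ denote the average over a period.

A Leray-Hopf solution on a time interval is a weak solution of \eqref{NSE} in
$C_{\mathrm w}(H)\cap L^2_{\mathrm{loc}}(V)$ such that
\begin{equation}\label{EI}
\|v(t)\|_2^2+2\int_{t_0}^t\|\nabla v\|_2^2\,dt'\leq
\|v(t_0)\|_2^2+2\int_{t_0}^t(g,v)\,dt'
\end{equation}
for almost every $t_0$ and all $t\geq t_0$.

\begin{definition}
For $t\in\R$, let $\Aw(t)$ be the set of values $v(t)$ of Leray-Hopf solutions
$v$ that are defined on $\R$ and bounded in $H$.
\end{definition}

The family $\Aw(t)$ is the weak pullback attractor. Its union $\Aw$ is the weak
global attractor of the evolutionary system formed by the Leray-Hopf solutions
for all the time shifts of $g$ (see \cite{C,CK,CL}). Only the definition above
will be used. We write $\dim$ for the topological dimension, which does not
exceed the Hausdorff and fractal dimensions. Our lower bounds hold in both the
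strong and the weak topology.

\begin{definition}
The dissipation wavenumber of the force $g$ is
\[
\kd(g):=\Big(\sup_v\,\limsup_{T\to\infty}\frac1T\int_0^T
\|\nabla v\|_2^2\,dt\Big)^{1/4},
\]
where the supremum is taken over all Leray-Hopf solutions on $[0,\infty)$.
\end{definition}

Since $2(g,v)\leq\|g\|_{V'}^2+\|\nabla v\|_2^2$, the energy inequality
\eqref{EI} yields
\begin{equation}\label{e:kd}
\kd(g)^4\leq\big\langle\|g\|_{V'}^2\big\rangle .
\end{equation}
The Landau-Lifshitz bound is the assertion that
$\dim\Aw(t)\leq C(1+\kd(g)^3)$ with an absolute constant $C$.

\section{Unstable manifolds and upper bounds}

Let $u$ be a smooth $T$-periodic $H$-valued function. It solves \eqref{NSE} with
the force defined by the left-hand side. Denote
\[
u\odot v:=u\otimes v+v\otimes u,\qquad B_uv:=\PP\,\dv(u\odot v).
\]
The linearization of \eqref{NSE} at $u$ is
\begin{equation}\label{e:lin}
\partial_t v-\Delta v+B_uv=0 .
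\end{equation}
Its solution operator $S$ over $[0,T]$ is compact and smoothing. Let $E^u$ be
the real spectral subspace of $S$ corresponding to the eigenvalues outside the
closed unit disc, and let
\[
N(u):=\dim E^u .
\]
This number does not depend on the choice of the initial time.

\begin{lemma}\label{l:ancient}
Assume that \eqref{e:lin} has $N$ linearly independent solutions on
$(-\infty,0]$ that decay exponentially in $H$ as $t\to-\infty$. Then
$N(u)\geq N$.
\end{lemma}
\begin{proof}
On the spectral complement of $E^u$ the powers of $S$ grow more slowly than any
exponential. Hence, for every such solution $v$, we have $v(-kT)\in E^u$ for all
$k\geq0$. Since $S$ is invertible on $E^u$, the solution is determined by
$v(0)\in E^u$.
\end{proof}

\begin{lemma}\label{l:manifold}
For every $t$, the set $\Aw(t)$ contains a closed $C^1$-embedded ball of
dimension $N(u)$. In particular, $\dim\Aw(t)\geq N(u)$.
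\end{lemma}
\begin{proof}
We can assume that $t=0$. The period map of \eqref{NSE} is smooth in a
neighborhood of $u(0)$ in $V$, and its derivative at $u(0)$ is $S$. By the strong
unstable manifold theorem (see, e.g., \cite{CHT}), there is a $C^1$ manifold
tangent to $E^u$ each point of which has a backward orbit converging to $u(0)$.
Such an orbit gives a strong solution on $(-\infty,0]$ that is bounded in $V$.
Continue it by a Leray-Hopf solution satisfying \eqref{EI} with $t_0=0$. The
result is a complete bounded Leray-Hopf solution. Finally, a closed ball in the
manifold is compact in $V$, so the strong and weak topologies of $H$ coincide on
it.
\end{proof}

The following estimates are known. The trace inequalities behind them also give
the bounds for Hausdorff and fractal dimensions in \cite{CFT,GT}. We include the
proof, since these are the estimates whose exponents will turn out to be optimal.

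\begin{proposition}\label{p:upper}
There is an absolute constant $C$ such that
\[
N(u)\leq C\big\langle\|\nabla u\|_{5/2}^{5/2}\big\rangle^{3/5},
\qquad
N(u)\leq C\big\langle\|\nabla u\|_2^4\big\rangle^{3/5}.
\]
\end{proposition}
\begin{proof}
Let $\phi_i(t)$, $1\leq i\leq N(u)$, be an $H$-orthonormal basis of the image of
$E^u$ at time $t$. Denote $\varrho=\sum|\phi_i|^2$ and
$\Theta=\sum\|\nabla\phi_i\|_2^2$. Volumes in $E^u$ grow over a period, so
Liouville's formula gives
\[
\langle\Theta\rangle\leq\Big\langle\int|\nabla u|\,\varrho\,dx\Big\rangle .
\]
The Lieb-Thirring and Sobolev inequalities (see \cite{T}) yield
$\|\varrho\|_{5/3}\leq C\Theta^{3/5}$ and $\|\varrho\|_3\leq C\Theta$. By
interpolation, $\|\varrho\|_2\leq C\Theta^{3/4}$. Thus the integral on the right
is bounded both by $C\|\nabla u\|_{5/2}\Theta^{3/5}$ and by
$C\|\nabla u\|_2\Theta^{3/4}$. It remains to apply Young's inequality and to note
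that $N(u)=\int\varrho\,dx\leq C\Theta^{3/5}$.
\end{proof}

\section{Amplifying pulse}

In this section we work in $\R^3$. Let $\Hc$ be the space of divergence-free
fields in $L^2(\R^3)^3$. In the similarity variables $\sigma=\log t$,
$\xi=x/\sqrt t$, the Stokes operator is replaced by
\[
L_0:=\Delta+\tfrac12(1+\xi\cdot\nabla).
\]
We will use the following result from \cite[Sections 3 and 4]{ABC}. The field
$\bar U$ there is a large multiple of an unstable vortex ring, and the eigenvalue
grows linearly with the multiple.

\begin{theorem}[Albritton, Bru\'e, Colombo]\label{t:ABC}
For every $a_0>0$ there is a divergence-free $\bar U\in C_c^\infty(\R^3)^3$ such
that the operator $L:=L_0-B_{\bar U}$ on $\Hc$ has an eigenvalue with real part
at least $a_0$. Moreover, $L$ generates a strongly continuous semigroup with a
negative essential growth bound.
\end{theorem}

Fix $a_0\geq1$ and such a field $\bar U$. Let $a\geq a_0$ be the largest real
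part of an eigenvalue of $L$. Let $\Pi$ be the spectral projection corresponding
to the eigenvalues with real part $a$, and let $E$ be its range, which is
finite-dimensional. Then for some $a_1\in(1/2,a)$,
\begin{equation}\label{e:semi}
\|e^{\sigma L}\|\leq Ce^{(a+1/2)\sigma},\qquad
\|e^{\sigma L}(1-\Pi)\|\leq Ce^{a_1\sigma},\qquad \sigma\geq0 .
\end{equation}

To switch the vortex on and off, we use smooth divergence-free fields
$U^\pm(\sigma,\xi)$, $\sigma\in[-1,0]$, compactly supported in $\xi$. We require
that $U^-=0$ and $U^+=\bar U$ near $\sigma=-1$, while $U^-=\bar U$ and $U^+=0$
near $\sigma=0$. Let $K$ be a closed ball centered at the origin that contains
all the supports. For $s\geq0$ define
\[
U_s(\sigma):=
\begin{cases}
U^-(\sigma+s+1), & -s-2\leq\sigma\leq-s-1,\\
\bar U, & -s-1\leq\sigma\leq-1,\\
U^+(\sigma), & -1\leq\sigma\leq0,\\
0, & \mbox{otherwise}.
\end{cases}
\]
The \emph{pulse} is the field
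\[
W_s(t,x):=t^{-1/2}U_s(\log t,x/\sqrt t),
\]
extended by zero to $t\leq0$. It is smooth and supported in
$[e^{-s-2},1]\times K$.

Now we describe how the pulse responds to an incoming perturbation. Let
$X:=L^\infty(0,1;C^1(K)^3)$. For $h\in X$, let $w$ be the $\Hc$-valued solution
of
\begin{equation}\label{e:scat}
\partial_t w-\Delta w=-\PP\,\dv F,\qquad F=W_s\odot(h+w),\qquad w(0)=0,
\end{equation}
and denote $\Fc_sh:=F$. For a constant field $c\in\R^3$, let
\[
\Tc_sc:=\Big(\iint\Fc_sc\,dx\,dt\Big)^\circ,
\]
where $\circ$ denotes the traceless part. Thus $\Tc_s$ is a linear map from
$\R^3$ to the traceless symmetric matrices. We denote its operator norm by
$|\Tc_s|$.

\begin{lemma}\label{l:pulse}
The fields $U^\pm$ can be chosen so that the following holds for some positive
constants $C$, $c_0$, and $s_0$.
\begin{itemize}
\item[(a)] $\iint|\Fc_sh|\,dx\,dt\leq Ce^{as}\|h\|_X$ for all $s\geq0$ and
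$h\in X$.
\item[(b)] $\Tc_s$ is continuous in $s$, and
$\max_{s\leq s'\leq s+1}|\Tc_{s'}|\geq c_0e^{(a-1/2)s}$ for all $s\geq s_0$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $w=t^{-1/2}\tilde w(\sigma,\xi)$ and $h=t^{-1/2}\tilde h(\sigma,\xi)$. Then
\begin{equation}\label{e:sim}
\partial_\sigma\tilde w=L_0\tilde w-B_{U_s}(\tilde w+\tilde h),\qquad
\iint F\,dx\,dt=\iint e^{3\sigma/2}\,U_s\odot(\tilde w+\tilde h)\,d\xi\,d\sigma ,
\end{equation}
and $\|B_{U_s}\tilde h\|_2\leq Ce^{\sigma/2}\|h\|_X$. The energy estimate shows
that the solution operators over the two switching intervals are bounded. Hence,
thanks to \eqref{e:semi},
\[
\|\tilde w(\sigma)\|_2\leq C\|h\|_X\int_{-s-2}^\sigma
e^{(a+1/2)(\sigma-\sigma')}e^{\sigma'/2}\,d\sigma'\leq Ce^{as}\|h\|_X,
\qquad \sigma\leq0 .
\]
The same change of variables as in \eqref{e:sim} now gives (a), for any choice of
$U^\pm$. The continuity of $\Tc_s$ follows from the continuous dependence of $w$
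on the coefficients.

To prove the lower bound, take $h=c=(1,0,0)$ and denote $\sigma_0=-s-1$. Then
$\tilde w(\sigma_0)=e^{\sigma_0/2}z^-$, where $z^-:=z(0)$ and
\[
\partial_\sigma z=L_0z-B_{U^-}(z+e^{\sigma/2}c),\qquad z(-1)=0 .
\]
Note that $z^-$ does not depend on $s$. Let
\[
z_1:=\big((L-\tfrac12)|_E\big)^{-1}\Pi B_{\bar U}c,\qquad z_*:=\Pi z^--z_1\in E .
\]
On $[\sigma_0,-1]$ we can solve for $\Pi\tilde w$ explicitly:
\[
\Pi\tilde w(\sigma)=e^{\sigma_0/2}e^{(\sigma-\sigma_0)L}z_*+e^{\sigma/2}z_1 .
\]
On the same interval $(1-\Pi)\tilde w=O(e^{(a_1-1/2)s})$ due to \eqref{e:semi}.

For $z_0\in E$, let $z(\sigma)=e^{(\sigma+1)L}z_0$ for $\sigma\leq-1$, and
continue $z$ to $[-1,0]$ as the solution of $\partial_\sigma z=L_0z-B_{U^+}z$.
Define
\[
\Wc z_0:=\int_{-\infty}^{-1}\!\int e^{3\sigma/2}(\bar U\odot z)^\circ\,d\xi\,d\sigma
+\int_{-1}^{0}\!\int e^{3\sigma/2}(U^+\odot z)^\circ\,d\xi\,d\sigma .
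\]
Now we substitute the above expression for $\tilde w$ in \eqref{e:sim}. The times
$\sigma\leq\sigma_0$ and the terms with $\tilde h$ contribute $O(1)$. Therefore,
\begin{equation}\label{e:asym}
\Tc_sc=e^{-(s+1)/2}\,\Wc e^{sL}z_*+O\big(e^{(a_1-1/2)s}\big).
\end{equation}

We claim that $U^\pm$ can be chosen so that $\Wc z_*\neq0$. By the energy
estimate, $z^-$ and $\Wc$ depend continuously on $U^\pm\in L^2(-1,0;L^\infty)$ as
long as these fields have a common compact support and stay bounded in
$L^\infty(-1,0;C^1)$. Thus it is enough to find suitable fields that are step
functions of $\sigma$, with no conditions at the endpoints, and then approximate
them by admissible ones. Let $\phi\in C_c^\infty(\R^3)^3$ be divergence-free.

If $U^-=\phi$ on $[-\beta,0]$ and $U^-=0$ elsewhere, then
$z^-=-\beta\,\partial_1\phi+o(\beta)$ as $\beta\to0$. The fields $\partial_1\phi$
are dense in $\Hc$, so $\Pi z^-\neq0$ for some $\phi$ and $\beta$. On the other
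hand, $U^-=0$ gives $z^-=0$. Since $z_1$ does not depend on $U^-$, one of these
two choices gives $z_*\neq0$. Fix an admissible $U^-$ with $z_*\neq0$.

If $U^+=\phi$ on $[-1,-1+\beta]$ and $U^+=0$ elsewhere, then the second term in
$\Wc z_*$ equals
\[
\beta e^{-3/2}\int(\phi\odot z_*)^\circ\,d\xi+o(\beta).
\]
Assume that this integral vanishes for all $\phi$. Then $\Sigma z_*$ is a
gradient for every traceless symmetric matrix $\Sigma$. Hence, at almost every
frequency $k$, all the vectors $\Sigma\hat z_*(k)$ are parallel to $k$. However,
these vectors span a space of dimension at least two whenever
$\hat z_*(k)\neq0$. This contradicts $z_*\neq0$. So the second term in $\Wc z_*$
is nonzero for some $U^+$, and it is zero for $U^+=0$. Since the first term does
not depend on $U^+$, the claim follows.

Finally, let $f(s):=e^{-as}\Wc e^{sL}z_*$, which is not identically zero. The
translates of $f$ span a finite-dimensional complex space on which the generator
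of translations has purely imaginary spectrum. Take an eigenfunctional of this
generator. It does not vanish at $f$, since the translates of $f$ span the space,
and it has the same modulus at all the translates. Therefore,
$\max_{[s,s+1]}|f|$ is bounded away from zero. Together with \eqref{e:asym}, this
proves (b).
\end{proof}

From now on $U^\pm$ are fixed as in Lemma~\ref{l:pulse}. The field emitted by a
pulse is described by the kernel $\Gc$ defined by
\[
\Gc(t,\cdot)\Sigma:=-e^{t\Delta}\PP\,\dv(\Sigma\delta_0),\qquad t>0,
\]
for symmetric matrices $\Sigma$. It vanishes on multiples of the identity. Being
a derivative of the Oseen kernel, it satisfies
\begin{equation}\label{e:oseen}
\Gc(t,x)=t^{-2}\Gc(1,x/\sqrt t),\qquad
|\partial_t^l\nabla^k\Gc(t,x)|\leq C_{k,l}\big(|x|+\sqrt t\big)^{-4-k-2l}.
\end{equation}
Since $\Gc$ is odd in $x$, the leading part of the emitted field vanishes at the
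center of the pulse. For this reason the next pulse will be slightly displaced,
and it will also be rotated. For $Q\in SO(3)$, denote
\[
W^Q_s(t,x):=QW_s(t,Q^{\top}x),\qquad
\Tc^Qc:=Q\,\Tc(Q^\top c)\,Q^\top .
\]
The pulse $W_s^Q$ satisfies Lemma~\ref{l:pulse} with $\Tc_s^Q$ in place of
$\Tc_s$.

\begin{lemma}\label{l:return}
Let $\Tc$ be a nonzero linear map from $\R^3$ to the traceless symmetric
matrices. Then there exist $y_0,y_1\in\mathbb{Q}^3$ and $Q_0,Q_1\in SO(3)$ such
that, for the $3\times3$ matrices $A_m:=\Gc(1,y_m)\Tc^{Q_m}$, the product
$A_1A_0$ has a nonzero eigenvalue.
\end{lemma}
\begin{proof}
Let $\mathcal S$ be the span of the matrices $\Gc(1,y)\Tc^Q$, $y\in\R^3$,
$Q\in SO(3)$. Taking the Fourier transform, we see that
$\Gc(1,\cdot)\Sigma\equiv0$ only if $\Sigma$ is a multiple of the identity. Hence
$\mathcal S\neq\{0\}$. Moreover, $\mathcal S$ is invariant under conjugation by
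$SO(3)$. Thus it is a sum of some of the three non-isomorphic irreducible
subspaces, which consist of the scalar, the antisymmetric, and the traceless
symmetric matrices. In particular, $\mathcal S$ is closed under transposition, so
the form $\operatorname{tr}(AB)$ does not vanish identically on $\mathcal S$.
Therefore $\operatorname{tr}(A_1A_0)\neq0$ for two of the spanning matrices. By
continuity, $y_0$ and $y_1$ can be taken rational.
\end{proof}

\section{Lattice of pulses}

Fix $\eta\in(0,1/8)$ and apply the results of Section 4 with $a_0=1+4/\eta$.
Constants may now depend on $\eta$. Let $M$ be large, and let $n$ be a positive
integer with $N:=n^3\leq M$. Define
\begin{equation}\label{e:param}
\rho:=\frac{2\pi}{n},\qquad \theta:=\frac1{\lceil M^{2\eta}\rceil},\qquad
P:=\theta^2\rho^2,\qquad \tau:=\frac PM,\qquad \mu:=M^{4\eta}.
\end{equation}
Here $\rho$ is the distance between the sites, $P$ is the time between two visits
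to a site, $\tau$ is the duration of a pulse, and $\mu$ is the size of the gain
per visit.

Let $s=s(M)$ be the smallest number such that $|\Tc_s|=\mu M^2$. Thanks to
Lemma~\ref{l:pulse}, it exists for large $M$, it tends to infinity with $M$, and
$e^{(a-1/2)s}\leq C\mu M^2\leq CM^3$. Since $a-1/2\geq4/\eta$, for large $M$ we
obtain
\begin{equation}\label{e:s}
e^s\leq M^\eta,\qquad
\iint|\Fc_sh|\,dx\,dt\leq Ce^{s/2}\mu M^2\|h\|_X\leq M^\eta\mu M^2\|h\|_X .
\end{equation}

Take $y_0,y_1\in\mathbb{Q}^3$ and $Q_0,Q_1\in SO(3)$, and extend them to
$2$-periodic sequences $y_m$, $Q_m$. Let $Y_0=0$ and $Y_{m+1}=Y_m+y_m$. Enumerate
the set $\{0,\dots,n-1\}^3$ as $\zeta_0,\dots,\zeta_{N-1}$. For an integer
$j=mN+i$, $0\leq i<N$, denote
\[
t_j:=jP/N,\qquad x_j:=\rho\,\zeta_i+\sqrt P\,Y_m .
\]
Now define
\begin{equation}\label{e:u}
u(t,x):=\sum_{j\in\Z}\sum_{l\in\Z^3}\tau^{-1/2}\,W_s^{Q_m}
\Big(\frac{t-t_j}{\tau},\frac{x-x_j-2\pi l}{\sqrt\tau}\Big).
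\end{equation}
Since $\tau\leq P/N$, at most one value of $j$ contributes at any time. For large
$M$ the terms with different $l$ have disjoint supports. The field $u$ is smooth
and $H$-valued. A shift of time by $2P$ translates it by
$\sqrt P(y_0+y_1)\in2\pi\mathbb{Q}^3$, so $u$ is periodic in time.

\begin{theorem}\label{t:lattice}
There exists $M_0$ such that for all $M\geq M_0$ and all $N=n^3\leq M$ one can
choose $y_0,y_1,Q_0,Q_1$ so that $N(u)\geq N$.
\end{theorem}
\begin{proof}
It is enough to show that every sequence of pairs $(M,n)$ with $M\to\infty$ has a
subsequence along which such a choice is possible. Passing to a subsequence, we
can assume that
\[
\Tc_s/|\Tc_s|\to\Tc\neq0 .
\]
Choose $y_m$, $Q_m$, and $A_m$ for this $\Tc$ by Lemma~\ref{l:return}. Fix
$r_0>0$ such that $r_0^{-2}A_1A_0$ has no eigenvalue on the unit circle and at
least one eigenvalue outside it. Let $r:=r_0\mu$, so that $r>2$ for large $M$.
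Below $C$ may depend on these choices, but not on $M$, $n$, or $j$.

\smallskip
\emph{Step 1. Equations for the incoming fields.}
Let $h_j\in X$, $j<0$, be such that $r^{-j/N}\|h_j\|_X$ is bounded. Let $F_j$ be
the response of the $j$-th pulse to $h_j$, that is,
\[
F_j(t_j+\tau t,\,x_j+\sqrt\tau\,x):=\tau^{-1/2}(\Fc_s^{Q_m}h_j)(t,x),
\]
where $\Fc_s^Q$ is defined by \eqref{e:scat} with $W_s^Q$ in place of $W_s$.
Since $\tau M=P$, it follows from \eqref{e:s} that
\begin{equation}\label{e:Fj}
\iint|F_j|\,dx\,dt\leq M^\eta\mu P^2\|h_j\|_X .
\end{equation}
For $t\leq0$ denote
\[
v_{j,l}(t,x):=\iint_{t'<t}\Gc(t-t',x-x'-2\pi l)F_j(t',x')\,dx'\,dt',
\qquad v:=\sum_{j<0}\sum_{l\in\Z^3}v_{j,l}.
\]
By the Poisson summation formula,$\partial_tv-\Delta v=-\PP\,\dv\sum_jF_j$ on $\TT^3$, where $F_j$ is extended
periodically. The contribution of the $j$-th pulse vanishes for $t\leq t_j$ and
is bounded in $H$ by $C_M\|h_j\|_X$. Hence $\|v(t)\|_2\leq C_M'r^{t/P}$.

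Let $R_j$ be the restriction to the $j$-th pulse,
\[
(R_jf)(t,x):=f(t_j+\tau t,\,x_j+\sqrt\tau\,x),\qquad (t,x)\in(0,1)\times K .
\]
Note that $R_jv_{j,0}$ is the solution $w$ of \eqref{e:scat} for the pulse
$W_s^{Q_m}$ and the incoming field $h_j$. Assume that
\begin{equation}\label{e:closure}
h_j=\sum_{j'\leq j,\ (j',l)\neq(j,0)}R_jv_{j',l},\qquad \forall j<0 .
\end{equation}
Then $R_jv=h_j+w$, so $\sum_jF_j=u\odot v$, and $v$ solves \eqref{e:lin}.
Moreover, if $v=0$, then all $F_j$ vanish, and so do all $h_j$.

We look for solutions of \eqref{e:closure} in the form $h_j=c_j+k_j$, with
$c_j\in\R^3$ and $k_j\in X$ satisfying
\begin{align}
c_j&=P^{-2}\,\Gc(1,y_{m-1})\iint F_{j-N}\,dx\,dt,\label{e:cj}\\
k_j&=\sum_{j'\leq j,\ (j',l)\neq(j,0)}R_jv_{j',l}
-P^{-2}\,\Gc(1,y_{m-1})\iint F_{j-N}\,dx\,dt.\label{e:kj}
\end{align}
Let $\mathcal Z$ be the Banach space of sequences $z=(c_j,k_j)_{j<0}$ with the
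norm
\[
\|z\|:=\sup_{j<0}\,r^{-j/N}\big(|c_j|+M^{2\eta}\|k_j\|_X\big).
\]
For a solution of \eqref{e:cj}--\eqref{e:kj}, $v=0$ implies $z=0$. Thus, due to
Lemma~\ref{l:ancient}, it suffices to find $N$ linearly independent solutions in
$\mathcal Z$.

\smallskip
\emph{Step 2. Estimates.}
Let $\|z\|\leq1$. Since $\tau^2|\Tc_s|=\mu P^2$, the contribution of $c_{j-N}$ to
the right-hand side of \eqref{e:cj} is
\[
\mu\,\Gc(1,y_{m-1})\frac{\Tc_s^{Q_{m-1}}}{|\Tc_s|}\,c_{j-N}
=\mu\big(A_{m-1}+o(1)\big)c_{j-N}.
\]
By \eqref{e:Fj}, the contribution of $k_{j-N}$ is at most
$C\mu M^{-\eta}r^{(j-N)/N}$. Therefore, the right-hand side of \eqref{e:cj}
equals
\begin{equation}\label{e:cest}
\mu A_{m-1}c_{j-N}+o(1)\,r^{j/N},
\end{equation}
where $o(1)\to0$ as $M\to\infty$, uniformly in $j$ and $z$.

Now we split the right-hand side of \eqref{e:kj} into three parts and estimate
them in $X$ using \eqref{e:oseen} and \eqref{e:Fj}. In each part $\Gc$ is
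evaluated at points with $|x|+\sqrt t\geq c\sqrt P\geq c\sqrt\tau$. So the
rescaled gradient $\sqrt\tau\,\nabla\Gc$ obeys the same bound as $\Gc$.

The first part consists of the term $(j',l)=(j-N,0)$ and the subtracted constant.
Here the argument of $\Gc$ differs from $(P,\sqrt P\,y_{m-1})$ by $O(\tau)$ in
time and by $O(\sqrt\tau)$ in space. Since $\sqrt{\tau/P}=M^{-1/2}$, this part is
bounded by
\[
CM^{-1/2}P^{-2}\iint|F_{j-N}|\leq CM^{\eta-1/2}\mu\,r^{-1}r^{j/N}.
\]

The second part consists of the remaining terms with $j-2N<j'\leq j$. For them
the spatial argument of $\Gc$ is $\rho q+O(\sqrt P)$ with
$q\in\Z^3\setminus\{0\}$, and each $q$ occurs twice. Since
$\sqrt P=\theta\rho$ and $\theta\to0$, this part is bounded by
\[
C\sum_{q\neq0}(\rho|q|)^{-4}\,M^\eta\mu P^2\,r^{j/N}
\leq C\theta^4M^\eta\mu\,r^{j/N}.
\]

The third part consists of the terms with $j'\leq j-2N$. We group them in blocks
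$j-(b+1)N<j'\leq j-bN$, $b\geq2$. The time argument of $\Gc$ is now at least $P$.
Within a block the points $x_{j'}+2\pi l$ are distinct elements of at most two
translates of $\rho\Z^3$. In addition,
\[
\sum_{q\in\Z^3}\big(|\rho q+x|+\sqrt P\big)^{-4}\leq CP^{-2},
\qquad\forall x\in\R^3 .
\]
Hence this part is bounded by
\[
CM^\eta\mu\sum_{b\geq2}r^{-b}\,r^{j/N}\leq CM^\eta\mu\,r^{-2}\,r^{j/N}.
\]

Combining the three bounds and using \eqref{e:param}, we see that the
$X$-norm of the right-hand side of \eqref{e:kj}, multiplied by
$M^{2\eta}r^{-j/N}$, does not exceed
\begin{equation}\label{e:kest}
CM^{3\eta}\big(M^{-1/2}+\theta^4\mu+\mu^{-1}\big)
\leq C\big(M^{3\eta-1/2}+M^{-\eta}\big).
\end{equation}
This tends to zero as $M\to\infty$.

\smallskip
\emph{Step 3. Counting the solutions.}
Thanks to \eqref{e:cest} and \eqref{e:kest}, the system
\eqref{e:cj}--\eqref{e:kj} has the form $\mathcal Lz=\mathcal Ez$, where
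\[
(\mathcal Lz)_j:=(c_j-\mu A_{m-1}c_{j-N},\;k_j),
\]
and $\mathcal E$ is a linear operator on $\mathcal Z$ whose norm tends to zero as
$M\to\infty$. In the variables $r^{-j/N}c_j$, the first component of $\mathcal L$
splits into $N$ copies, one for each site, of the operator
\[
(c^{(m)})_{m<0}\mapsto\big(c^{(m)}-r_0^{-1}A_{m-1}c^{(m-1)}\big)_{m<0}
\]
on bounded sequences in $\R^3$. This operator does not depend on $M$ or $n$. By
the choice of $r_0$, the underlying $2$-periodic recurrence is hyperbolic and has
a nontrivial unstable subspace. Therefore the operator has a nontrivial kernel.
It also has a bounded right inverse, obtained by solving the stable component
forward from $m=-\infty$ and the unstable component backward from $m=-1$.

Consequently, $\dim\ker\mathcal L\geq N$, and $\mathcal L$ has a right inverse
$\mathcal R$ with $\|\mathcal R\|\leq C$. For large $M$ we have
$\|\mathcal R\mathcal E\|<1$. Then $(1-\mathcal R\mathcal E)^{-1}$ maps
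$\ker\mathcal L$ injectively into the space of solutions of
$\mathcal Lz=\mathcal Ez$, which concludes the proof.
\end{proof}

It remains to estimate the size of $u$ and of the corresponding force
\[
g:=\partial_tu-\Delta u+\PP\,\dv(u\otimes u).
\]

\begin{lemma}\label{l:size}
The fields $u(t)$ and $g(t)$ vanish unless $t=t_j+t'$ for some $j$ and some
$t'\in[e^{-2}M^{-\eta}\tau,\tau]$. In that case
\[
\|u(t)\|_2\leq Ct'^{\,1/4},\qquad \|u(t)\|_3\leq C,\qquad
\|\nabla u(t)\|_p^p\leq C_p\,t'^{\,3/2-p},\qquad
\|g(t)\|_{V'}^2\leq Ct'^{\,-1/2},
\]
for $1\leq p<\infty$. The constants depend only on $\eta$ and $p$.
\end{lemma}
\begin{proof}
The first statement follows from \eqref{e:s}. Up to a rigid motion, we have
\[
u(t,x)=t'^{\,-1/2}U_s\big(\log(t'/\tau),x/\sqrt{t'}\big).
\]
The fields $U_s$ are supported in $K$, and their derivatives are bounded
uniformly in $s$. This gives the bounds for $u$. Moreover, $g=\PP f$, where
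$|f|\leq Ct'^{\,-3/2}$ and $f$ is supported in a ball of radius $C\sqrt{t'}$.
Hence $\|g\|_{V'}\leq C\|f\|_{6/5}\leq Ct'^{\,-1/4}$.
\end{proof}

\section{Dimension of the weak global attractor}

Now we apply Theorem~\ref{t:lattice} in two regimes. In the first one the pulses
follow each other as closely as possible.

\begin{theorem}\label{t:main}
For every $\delta>0$ there exists $G_0$ with the following property. For every
$G\geq G_0$ there are a smooth time-periodic force $g$ and a smooth time-periodic
solution $u$ of \eqref{NSE} such that
\[
\sup_t\|g(t)\|_{V'}\leq G,\qquad \sup_t\|\nabla u(t)\|_2\leq G,
\]
and
\[
\dim\Aw(t)\geq N(u)\geq G^{12/5-\delta},\qquad\forall t\in\R .
\]
Moreover, $\kd(g)\leq G^{1/2}$. In particular, the Landau-Lifshitz bound does not
hold for smooth time-periodic forces, and neither does any bound of the form
$C(1+\kd(g)^\gamma)$ with $\gamma<24/5$.
\end{theorem}
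\begin{proof}
Choose $\eta\in(0,1/8)$ such that $12/(5+15\eta)>12/5-\delta$, and apply
Theorem~\ref{t:lattice} with $M=N=n^3$. Due to \eqref{e:param}, we have
$\tau\geq cN^{-5/3-4\eta}$. Hence $t'\geq cN^{-5/3-5\eta}$ in
Lemma~\ref{l:size}, and
\[
\|g(t)\|_{V'}+\|\nabla u(t)\|_2\leq C_1N^{(5+15\eta)/12},\qquad\forall t .
\]
Let $n$ be the largest integer for which the right-hand side does not exceed $G$.
Then $N\geq cG^{12/(5+15\eta)}\geq G^{12/5-\delta}$ for large $G$. It remains to
use Lemma~\ref{l:manifold} and \eqref{e:kd}.
\end{proof}

Together with Proposition~\ref{p:upper}, this determines the growth of the
largest possible number of unstable directions.

\begin{corollary}
Let $\mathcal N(G)$ be the largest value of $N(u)$ over all smooth time-periodic
$H$-valued $u$ with $\sup_t\|\nabla u\|_2\leq G$. Then
\[
\lim_{G\to\infty}\frac{\log\mathcal N(G)}{\log G}=\frac{12}5 .
\]
The exponent $3/5$ cannot be lowered in either estimate of
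Proposition~\ref{p:upper}.
\end{corollary}
\begin{proof}
The limit and the optimality of the second estimate follow from
Proposition~\ref{p:upper} and Theorem~\ref{t:main}. For the first estimate, note
that there are $N/P$ pulses per unit time. Hence, for $M=N$, Lemma~\ref{l:size}
gives
\[
\big\langle\|\nabla u\|_{5/2}^{5/2}\big\rangle\leq\frac{CN\log N}{P}
\leq CN^{5/3+4\eta}\log N,
\]
where $\eta>0$ is arbitrarily small.
\end{proof}

In the second regime the number of sites is fixed and the pulses become very
short. This shows that the mean dissipation rate, which controls the dimension in
the 2D case, gives no control in the 3D case. It also shows that the exponent
$5/2$ in Proposition~\ref{p:upper} cannot be replaced by a smaller one, whatever
the form of the bound.

\begin{theorem}\label{t:mean}
Let $2\leq p<5/2$. There is a constant $C$ such that for every $N_0$ and every
$\epsilon>0$ there exist a smooth time-periodic force $g$ and a smooth
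time-periodic solution $u$ of \eqref{NSE} with
\[
\kd(g)^4\leq\big\langle\|g\|_{V'}^2\big\rangle\leq\epsilon,\qquad
\big\langle\|\nabla u\|_p^p\big\rangle\leq\epsilon,\qquad
\sup_t\|u\|_2\leq\epsilon,\qquad \sup_t\|u\|_3\leq C,
\]
and
\[
\dim\Aw(t)\geq N(u)\geq N_0,\qquad\forall t\in\R .
\]
\end{theorem}
\begin{proof}
Fix $0<\eta<(5/2-p)/4$ and $n$ with $N=n^3\geq N_0$. We apply
Theorem~\ref{t:lattice} and let $M\to\infty$. Note that
$c_NM^{-4\eta}\leq P\leq1$ and $\tau\leq1/M$ for large $M$. Thanks to
Lemma~\ref{l:size},
\[
\big\langle\|\nabla u\|_p^p\big\rangle+\big\langle\|g\|_{V'}^2\big\rangle
\leq\frac{CN}{P}\big(\tau^{5/2-p}+\tau^{1/2}\big)
\leq C_NM^{p-5/2+4\eta},
\]
which tends to zero. The same lemma gives $\|u\|_2\leq C\tau^{1/4}$ and
$\|u\|_3\leq C$. Now the theorem follows from Lemma~\ref{l:manifold} and
\eqref{e:kd}.
\end{proof}

Finally, we note that the time dependence of the force is used to switch the
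vortex off and move it to the next site. Our results show that a proof of the
Landau-Lifshitz bound for time-independent forces, if the bound is true there,
would have to use that the force is steady. The trace estimates do not.

\end{document}
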